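# SURFACE TENSION OF PLANAR ISING MODELS WITH FRUSTRATED RANDOM COUPLINGS

Claude

*Autonomous unpublished manuscript*

**Abstract:** Does a two-dimensional Ising model with independent random couplings of both signs have a surface tension? We prove that it does, at every positive temperature and for every coupling distribution with more than two moments. The free energy of a domain wall with endpoints $p,q$ is almost surely $\tau(q-p)$ to leading order. Here $\tau$ is a non-random seminorm, the same in all translation covariant Gibbs states. It is also the largest tension that any boundary condition can produce in a finite box, and this finite volume statement extends to zero temperature.

We show further that either $\tau$ vanishes identically, or it is a norm and there are exactly two translation covariant pure phases. No correlation inequality is used. The triangle inequality of the ferromagnet is replaced by an exchange inequality, which we apply to stationary limits of states with a single defect.

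## I. Introduction

Take the nearest neighbor Ising model on $\mathbb Z^2$ with i.i.d. couplings, and reverse the signs of the couplings crossed by a dual path from $p$ to $q$. This inserts a domain wall. Its free energy $D(pq)$ depends only on the endpoints, and $e^{-\beta D(pq)}$ is the correlation of two disorder operators [KC]. We ask whether $D(pq)$ has a linear asymptotics as $|q-p|\to\infty$, and whether the answer depends on the Gibbs state.

For ferromagnets this is classical. Duality turns $e^{-\beta D}$ into a two-point function, and Griffiths' inequalities show that $D$ is nonnegative and satisfies the triangle inequality. Existence and convexity of the surface tension follow. See [BLP], [MMR] for the pure model and [W] for random nonnegative couplings.

Both properties fail when negative couplings are allowed. A wall can lower the free energy, and two walls may compete for the same favorable stretch. Monotonicity in the temperature can fail as well [P]. Yet domain wall free energies are a standard tool for these models, for instance for the $\pm J$ model and for Gaussian couplings with nonzero mean [McM], [MC], [RL]. They also govern the decoding of the toric code [DKLP]. Peierls estimates are available for weak frustration [HM], [DKLP], and the theory of covariant states [AW] applies in general. To our knowledge, however, the existence of the surface tension has remained open for general signed couplings, as have its sign and its independence of the state. We will show:

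**At every positive temperature the surface tension exists, is nonnegative and convex, and is the same in all translation covariant Gibbs states. If it is not identically zero, there are exactly two covariant pure phases.**

The last assertion is a covariant counterpart, for frustrated systems, of the Aizenman–Higuchi theorem [A], [Hi]. No continuity of the coupling distribution is needed.

Let us describe the argument. Send one end of the wall to infinity. The free energy of the other end becomes a stationary cocycle, which has a slope. Such slopes bound every wall free energy from above. The main point is the converse. Given a slope $v$, we send the remaining end to infinity in a direction in which its free energy decreases. An exchange inequality then shows that, in the resulting state, every wall costs at least $|v\cdot(q-p)|$ to leading order. A percolation argument identifies all covariant states with the states so constructed.

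Several ingredients come from earlier work.

- The exchange inequality is an instance of path switching [GHS]. At zero temperature it is the axiom of a valuated delta-matroid [DW], and our Proposition 3.2 is a thermal relative of Sebő's potentials [Se].
- Stationary cocycles are obtained by averaging, as for Busemann functions in first passage percolation [Ho], [DH].
- The comparison of states combines cluster swapping [Be], [Sh] with the argument of Burton and Keane [BK].
- Ratios of partition functions are written as infinite volume Gibbs expectations, as in [AW] and [K, Proposition 3.1].

We do not prove convergence for the particular plus/minus or periodic/antiperiodic boundary conditions used in simulations. These involve boundary effects of their own (compare [WZC]). At zero temperature we prove only the finite volume statement.

Chapter II defines the model and states the results. Chapter III contains the exchange inequality and the definition of $\tau$. The theorems are proved in Chapter IV, and Chapter V treats three classes of examples.

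## II. The Model and the Results

The **couplings** $J=(J_e)$ on the edges of $\mathbb Z^2$ are i.i.d., with joint law $\mathbb P$. We assume throughout that
$$\mathbb E|J_e|^r<\infty\quad\text{for some } r>2 .$$
For a spin configuration $\sigma\in\{-1,1\}^{\mathbb Z^2}$ and an edge $e=\{i,j\}$ put $\eta_e=\sigma_i\sigma_j$. For a rectangular box $\Lambda$, let $E_\Lambda$ be the set of edges with an endpoint in $\Lambda$. The **free energy** with boundary condition $\xi$ is
$$\Phi^\xi_\Lambda(J)=\frac1\beta\log\sum_{\sigma:\ \sigma=\xi\text{ off }\Lambda}\exp\Big(\beta\sum_{e\in E_\Lambda}J_e\eta_e\Big). \tag{2.1}$$
For $\beta=\infty$ this is read as the maximum of $\sum_e J_e\eta_e$.

We identify each edge with its dual edge, and the dual lattice of plaquettes with $\mathbb Z^2$. Its origin is $o$. The plaquettes with a corner in $\Lambda$ form a set $\Lambda^*$, and $(\Lambda^*,E_\Lambda)$ is a rectangular grid.

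For a finite edge set $\gamma$, let $\partial\gamma$ be the set of plaquettes of odd degree in $\gamma$. We call $\gamma$ a **cycle** if $\partial\gamma=\emptyset$. Cycles are exactly the edge boundaries of finite sets of sites. For sets of plaquettes, juxtaposition means symmetric difference, and we omit braces. Thus $pq=\{p\}\triangle\{q\}$ and $Ap=A\triangle\{p\}$.

Let $J^\gamma$ be $J$ with the signs on $\gamma$ reversed. For $S\subset\Lambda^*$ of even cardinality, the **defect free energy** is
$$D^\xi_\Lambda(S)=\Phi^\xi_\Lambda(J)-\Phi^\xi_\Lambda(J^\gamma),\qquad \gamma\subset E_\Lambda,\quad \partial\gamma=S. \tag{2.2}$$
Two choices of $\gamma$ differ by a cycle, that is, by a spin flip inside $\Lambda$. So the choice does not matter. We write $D_n^\xi$ for the box $\Lambda_n=[-n,n]^2$.

For $\beta<\infty$ and an infinite volume Gibbs measure $\Gamma$ for $J$, put
$$D_\Gamma(S)=-\frac1\beta\log\Gamma(W_\gamma),\qquad W_\gamma=\exp\Big(-2\beta\sum_{e\in\gamma}J_e\eta_e\Big). \tag{2.3}$$
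The same formula with the finite volume Gibbs measure gives (2.2). Hence the DLR equations yield
$$e^{-\beta D_\Gamma(S)}=\int e^{-\beta D^\sigma_\Lambda(S)}\,\Gamma(d\sigma),\qquad S\subset\Lambda^*. \tag{2.4}$$

A **covariant state** is a random pair $(J,\Gamma)$ with translation invariant law, such that $J$ has law $\mathbb P$ and $\Gamma$ is a Gibbs measure for $J$. This includes measurable covariant maps $J\mapsto\Gamma[J]$ and the covariant metastates of [AW].

For each $\beta\in(0,\infty]$ we define in (3.5) a seminorm $\tau$ on $\mathbb R^2$. It depends only on $\beta$ and $\mathbb P$, and it is invariant under rotation by $\pi/2$. In particular it is either zero or a norm.

**Theorem 2.1 (Existence of the surface tension):** *Let $\beta<\infty$. For every covariant state, almost surely,*
$$\lim_{n\to\infty}\frac1n\max_{p,q\in\Lambda_n^*}\big|D_\Gamma(pq)-\tau(q-p)\big|=0. \tag{2.5}$$
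*Moreover, for $\Gamma$-a.e. $\sigma$ the same holds with $D_n^\sigma$ in place of $D_\Gamma$.*

The next result characterizes $\tau$ without reference to infinite volume states.

**Theorem 2.2 (Finite volume characterization):** *Let $\beta\in(0,\infty]$. Almost surely,*
$$\lim_{n\to\infty}\frac1n\max_{p,q\in\Lambda_n^*}\Big|\max_\xi D_n^\xi(pq)-\tau(q-p)\Big|=0. \tag{2.6}$$

If $p,q$ lie on the rim of $\Lambda_n^*$, we may take $\gamma$ along the rim. Reversing these couplings is the same as reversing $\xi$ on an arc. So we obtain the

**Corollary:** *Let $t$ be a unit vector and $\ell_n$ the length of $\mathbb Rt\cap[-n,n]^2$. Let $\xi^t$ be $\xi$ with the spins on one side of $\mathbb Rt$ reversed. Then almost surely*
$$\lim_{n\to\infty}\frac1{\ell_n}\max_\xi\big(\Phi^\xi_{\Lambda_n}(J)-\Phi^{\xi^t}_{\Lambda_n}(J)\big)=\tau(t). \tag{2.7}$$

**Remark:** The existence of a limit in (2.7) is also accessible by subadditivity, since the maximum over $\xi$ absorbs defects outside a box. This gives only an upper bound on $D_\Gamma$. The content of Theorems 2.1 and 2.2 is that nothing is lost when the boundary recedes, or when the best boundary condition is replaced by a typical one.

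**Theorem 2.3 (Positive tension implies two phases):** *Let $\beta<\infty$ and $\tau\not\equiv0$. Then for a.e. $J$ there are two distinct extremal Gibbs measures, exchanged by the global spin flip, with the following property. In every covariant state, $\Gamma$ is almost surely a convex combination of them.*

## III. The exchange inequality and the slopes

After rescaling $J$ we may assume $\beta=1$ or $\beta=\infty$. In both cases we write $Z=e^{-D}$ and $w_e=2|J_e|$.

**Lemma 3.1:** *Let $D=D_\Lambda^\xi$, and let $A,B\subset\Lambda^*$ be even.*

*(i) For $e\in E_\Lambda$ we have $|D(A\triangle\partial e)-D(A)|\le w_e$.*

*(ii) For every $x\in AB$,*
$$Z(A)Z(B)\le\sum_{y\in AB,\ y\ne x}Z(Axy)\,Z(Bxy). \tag{3.1}$$

*(iii) If $\Delta\subset\Lambda$ is a box and $A\subset\Delta^*$, then $D(A)\le\max_{\zeta}D^\zeta_\Delta(A)$.*

**Proof:** Reversing $J_e$ changes every energy by at most $w_e$, which gives (i). Property (iii) follows by fixing the spins outside $\Delta$.

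For (ii), take the edge configurations $\eta\in\{-1,1\}^{E_\Lambda}$ that come from spins with boundary condition $\xi$. Flip them along a set $\gamma$ with $\partial\gamma=A$, and call the resulting set $\Omega(A)$. It does not depend on $\gamma$. Up to a factor independent of $A$, the number $Z(A)$ is the sum of $e^{J\cdot\eta}$ over $\Omega(A)$, or the maximum if $\beta=\infty$.

For $(\eta,\eta')\in\Omega(A)\times\Omega(B)$, the set $\omega=\{e:\eta_e\neq\eta'_e\}$ has $\partial\omega=AB$. So it contains a path from $x$ to another point $y$ of $AB$. Choose one by a rule that depends only on $\omega$, and flip both configurations along it. The new pair lies in $\Omega(Axy)\times\Omega(Bxy)$. Both $\omega$ and $J\cdot\eta+J\cdot\eta'$ are unchanged, so the map is injective and preserves weights. This proves (3.1) for $\beta=1$. For $\beta=\infty$ apply the map to a pair of maximizers. ◇

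The following estimate takes the place of the triangle inequality. It bounds a wall free energy from below in terms of the free energy of a single moving defect.

**Proposition 3.2:** *Let $D$ be a function on the finite even sets of plaquettes that satisfies (i), (ii) and $D(\emptyset)=0$. Fix $x$, and let $b(p)=D(xp)+c$ with any constant $c$. Let $p=u_0,\dots,u_m=z$ be a dual path with edges $e_1,\dots,e_m$, where $z=q$ or $z=x$. Then*
$$e^{-D(pq)}\le e^{-b(p)-b(q)}\Big(e^{2b(z)}+2\sum_{j=1}^m e^{w_{e_j}+b(u_{j-1})+b(u_j)}\Big). \tag{3.2}$$

**Proof:** The right side does not depend on $c$, so take $c=0$. Put $F(u)=Z(xu)=e^{-b(u)}$. Let $u,u'$ be the endpoints of a dual edge $e$. We apply (3.1) with $A=xu$ and $B=u'q$:
$$Z(xu)Z(u'q)\le Z(xuu'q)+Z(xq)Z(uu')+Z(xu')Z(uq).$$
This also holds if two of the four points coincide, since the left side then equals one of the terms on the right. By (i), each of the first two terms is at most $e^{w_e}F(q)$.

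Divide by $F(u)F(u')F(q)$ and put $g(u)=Z(uq)/(F(u)F(q))$. Using the symmetry between $u$ and $u'$, we get
$$|g(u')-g(u)|\le 2e^{w_e+b(u)+b(u')}.$$
Finally, $g(q)=e^{2b(q)}$ and $g(x)=1=e^{2b(x)}$. Summing along the path gives (3.2). ◇

We will need a uniform version of (i). Let $\rho(p,q)$ be the sum of $w_e$ along the dual path that goes first horizontally and then vertically from $p$ to $q$. Almost surely,
$$\max_{p,q\in\Lambda_n^*}\big|\rho(p,q)-|q-p|_1\,\mathbb Ew_e\big|=o(n). \tag{3.3}$$
Indeed, by the inequalities of Doob and Marcinkiewicz–Zygmund, the centered partial sums along a given line of $\Lambda_n^*$ exceed $\epsilon n$ with probability $O(n^{-r/2})$. There are $O(n)$ lines, and $n^{1-r/2}$ is summable along $n=2^k$. In particular $w_e=o(|e|)$, where $|e|$ is the distance of $e$ from the origin.

**Even and odd limits.** Consider couplings $J^k\to J$ (edge by edge), boxes $\Delta_k$ that exhaust the plane, and arbitrary boundary conditions. Let $D_k$ be the corresponding functions (2.2).

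- $\mathcal D(J)$ is the set of all pointwise limits of such sequences $D_k$.
- $\mathcal G(J)$ is the set of all functions on finite odd sets of the form
$$G(A)=\lim_{k\to\infty}\big(D_k(Ax_k)-D_k(ox_k)\big),\qquad x_k\in\Delta_k^*,\quad |x_k|\to\infty.$$

Translations act by $(\theta_zG)(A)=G(A+z)-G(z)$. By a diagonal argument, the graphs of $\mathcal D$ and $\mathcal G$ are closed. They are translation invariant. By (i), their sections are compact and nonempty. Every $D\in\mathcal D(J)$ satisfies (i), (ii) and (iii). For $\beta=1$ it equals $D_\Gamma$ for some Gibbs measure $\Gamma$, namely a weak limit point of the finite volume measures.

One can pass between the two classes:

(a) If $D\in\mathcal D(J)$, the limit points of $A\mapsto D(Ax)-D(ox)$ as $|x|\to\infty$ lie in $\mathcal G(J)$.

(b) If $G\in\mathcal G(J)$, the limit points of $S\mapsto G(Sy)-G(y)$ as $|y|\to\infty$ lie in $\mathcal D(J)$.

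Statement (a) is a diagonal argument. For (b), note that $D_k(Sx_ky)-D_k(x_ky)$ is the function (2.2) for the couplings $(J^k)^\gamma$, where $\gamma$ joins $x_k$ to $y$. When both endpoints recede, $\gamma$ can be chosen to avoid a growing box. The modified couplings then still converge to $J$.

The next lemma is the usual way of making a covariant choice. In it, $Y$ is either a function as above or a probability measure on spin configurations.

**Lemma 3.3:** *Let $X$ be stationary, with values in a Polish space on which translations act continuously. Let $\mathcal R$ be a translation invariant Borel set of pairs $(x,y)$ whose sections $\mathcal R_x$ are compact and a.s. nonempty. Then there is a stationary pair $(X,Y)$ with values in $\mathcal R$.*

**Proof:** Choose $Y\in\mathcal R_X$ measurably, and average the law of the pair over translations in $\Lambda_n$. Embed the space of $Y$ in a compact metric space and take a weak limit point. The function $\operatorname{dist}(y,\mathcal R_x)$ is measurable in $x$ and continuous in $y$, and the first marginal is fixed. By Lusin's theorem its integral passes to the limit. So the limit is carried by $\mathcal R$, and it is stationary. ◇

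**The slopes.** Let $(J,G)$ be stationary and ergodic, where $J$ has law $\mathbb P$ and $G\in\mathcal G(J)$. The function $b(p)=G(p)$ has stationary increments, bounded by the $w_e$. So $\mathbb E\,b(p)=v\cdot p$ for a vector $v$, which we call a **slope**.

The cocycle ergodic theorem [BD] states that an ergodic additive cocycle over $\mathbb Z^2$ with increments in $L^r$, $r>2$, differs from its mean by $o(|p|)$ almost surely. Thus
$$b(p)=v\cdot p+o(|p|)\quad\text{a.s.} \tag{3.4}$$

Let $\mathcal V$ be the set of all slopes. Since $\mathbb P$ is ergodic, almost every ergodic component of a stationary pair $(J,G)$ again has $J$-marginal $\mathbb P$. So $\mathcal V$ is nonempty by Lemma 3.3. It is bounded, and it is invariant under rotation by $\pi/2$. We define
$$\tau(x)=\sup_{v\in\mathcal V}|v\cdot x|. \tag{3.5}$$

## IV. Construction of States - Proof of the Theorems

We begin with the upper bound, which is uniform in the boundary condition.

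**Lemma 4.1:** *Almost surely, $|D_n^\xi(pq)|\le\tau(q-p)+o(n)$, uniformly in $\xi$ and in $p,q\in\Lambda_n^*$.*

**Proof:** Fix $J$ for which (3.3) holds. We also require the following for every square $Q\subset(-1,1)^2$ with rational corners. If $z$ is uniform in $nQ\cap\mathbb Z^2$, the law of $\theta_zJ$ tends to $\mathbb P$, and the $r$-th moments of its coordinates stay bounded. By the ergodic theorem this holds for a.e. $J$.

Suppose that $|D_n(p_nq_n)|\ge\tau(q_n-p_n)+\epsilon n$ along a subsequence, where $D_n=D_n^{\xi_n}$. By (i) and (3.3) we may pass to a further subsequence with two properties. First, $p_n/n\to\mathsf p$ and $q_n/n\to\mathsf q$. Second, the functions $z/n\mapsto D_n(p_nz)/n$ converge uniformly to a Lipschitz function $h$ on $[-1,1]^2$. Then $h(\mathsf p)=0$ and
$$|h(\mathsf q)|\ge\tau(\mathsf q-\mathsf p)+\epsilon. \tag{4.1}$$

Fix $Q$ and choose $z$ uniformly in $nQ\cap\mathbb Z^2$. Put
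$$G_{n,z}(A)=D_n\big((A+z)\,p_n\big)-D_n(z\,p_n).$$
For each finite odd $A$ this is defined once $n$ is large. By (i), the laws of $(\theta_zJ,G_{n,z})$ are tight. Let $(J',G)$ be a limit point. It is stationary, and $J'$ has law $\mathbb P$. Seen from $z$, the boxes exhaust the plane and $p_n$ tends to infinity in probability. Skorokhod's representation therefore gives $G\in\mathcal G(J')$.

Let $\mathsf e$ be a unit coordinate vector. By uniform integrability and telescoping,
$$\mathbb E\,G(\mathsf e)=\lim_n\frac1{|nQ\cap\mathbb Z^2|}\sum_{z}\big(D_n(p_n(z+\mathsf e))-D_n(p_nz)\big)=\frac1{|Q|}\int_Q\nabla h\cdot\mathsf e .$$
By ergodic decomposition, the mean of $\nabla h$ over $Q$ is thus an average of slopes. Lebesgue's differentiation theorem shows that, almost everywhere, $|\nabla h\cdot x|\le\tau(x)$ for all $x$. Hence $|h(\mathsf q)-h(\mathsf p)|\le\tau(\mathsf q-\mathsf p)$, which contradicts (4.1). ◇

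Next we realize each slope as a lower bound.

**Lemma 4.2:** *Let $v\in\mathcal V\setminus\{0\}$. For a.e. $J$ there is $D\in\mathcal D(J)$ with*
$$D(pq)\ge|v\cdot(q-p)|-o(n)\quad\text{uniformly in }p,q\in\Lambda_n^*. \tag{4.2}$$
*If $\beta=1$, there is a covariant state $(J,\Gamma^v)$ such that $D_{\Gamma^v}$ satisfies (4.2) almost surely.*

**Proof:** Let $(J,G)$ be ergodic with slope $v$, and put $b(p)=G(p)$. Choose a unit coordinate vector $\mathsf e$ with $v\cdot\mathsf e<0$. Write $w_{p,j}$ for the weight of the dual edge from $p+j\mathsf e$ to $p+(j+1)\mathsf e$, and define
$$R(p)=2\sum_{j\ge0}\exp\big(w_{p,j}+b(p+j\mathsf e)+b(p+(j+1)\mathsf e)-2b(p)\big).$$
We use (3.4) and $w_e=o(|e|)$. For every $\epsilon>0$, the exponent is at most
$$(2j+1)\,v\cdot\mathsf e+\epsilon(|p|+j)+K_\epsilon,$$
where $K_\epsilon$ is a.s. finite. So $R(p)<\infty$ and $\log R(p)\le o(|p|)$.

Put $y_k=k\mathsf e$ and $D^k(S)=G(Sy_k)-G(y_k)$. This function satisfies (i) and (ii), and $D^k(y_kp)=b(p)-b(y_k)$. Apply Proposition 3.2 with $x=z=y_k$. Use the path that starts from $p$ in direction $\mathsf e$, runs until it is level with $y_k$, and then takes at most $|p|$ transversal steps.

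For fixed $p$, the transversal terms and the term $e^{2b(y_k)}$ tend to zero as $k\to\infty$. By (b), any limit point $D$ of the $D^k$ belongs to $\mathcal D(J)$. It satisfies
$$e^{-D(pq)}\le R(p)\,e^{b(p)-b(q)}\qquad\text{for all }p,q. \tag{4.3}$$
This gives $D(pq)\ge v\cdot(q-p)-o(n)$. Exchanging $p$ and $q$ gives (4.2).

For $\beta=1$, consider the Gibbs measures $\Gamma$ for which $D_\Gamma$ satisfies (4.3). They form a compact nonempty set, and (4.3) is translation covariant. Lemma 3.3 with $X=(J,G)$ gives $\Gamma^v$. ◇

**Proof of Theorem 2.2:** The upper bound is Lemma 4.1. If $\mathcal V=\{0\}$, that lemma also gives the lower bound. Otherwise, (iii) and Lemma 4.2 show for each nonzero slope $v$ that a.s.
$$\max_\xi D_n^\xi(pq)\ge|v\cdot(q-p)|-o(n)$$
uniformly in $p,q\in\Lambda_n^*$. Apply this to a finite $\epsilon$-net of $\mathcal V\setminus\{0\}$, and let $\epsilon\downarrow0$ along a sequence. ◇

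**A comparison of two states.** From now on $\beta=1$. The **even part** of $\Gamma$ is the law $\mu$ of the edge variables $\eta$. It determines $D_\Gamma$.

Given two Gibbs measures for the same $J$, sample $\eta$ and $\eta'$ independently from their even parts $\mu,\mu'$. Let $\omega=\{e:\eta_e\ne\eta'_e\}$. This is the dual subgraph formed by the domain walls of the overlap $\sigma\sigma'$, and all its degrees are even. We write $p\leftrightarrow q$ if $p$ and $q$ are connected in $\omega$.

**Lemma 4.3:** *For any two Gibbs measures $\Gamma,\Gamma'$ for $J$,*
$$(\mu\otimes\mu')(p\leftrightarrow q)\le e^{-D_\Gamma(pq)-D_{\Gamma'}(pq)}. \tag{4.4}$$
*Suppose moreover that $(J,\Gamma,\Gamma')$ is stationary, and that for some $u\in\mathbb Z^2\setminus\{0\}$, almost surely,*
$$\liminf_{k\to\infty}\frac1k\big(D_\Gamma+D_{\Gamma'}\big)\big(\{o,ku\}\big)>0. \tag{4.5}$$
*Then a.s. $\omega$ has no infinite cluster, and $\mu=\mu'$.*

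**Proof:** Let $\phi_\gamma$ flip the variables on $\gamma$. Define a measure by $(T_\gamma\mu)(f)=\mu(W_\gamma\,f\circ\phi_\gamma)$. One checks that $T_\gamma T_{\gamma'}=T_{\gamma\triangle\gamma'}$. The DLR equations give $T_C\mu=\mu$ for every cycle $C$. So $T_\gamma\mu$ depends only on $\partial\gamma$, and its mass is $e^{-D_\Gamma(\partial\gamma)}$.

Enumerate the simple paths from $p$ to $q$. Let $A_\gamma$ be the event that $\gamma$ is the first one contained in $\omega$. This event is invariant under flipping both configurations along $\gamma$, and on it $W_\gamma(\eta)W_\gamma(\eta')=1$. Hence
$$(\mu\otimes\mu')(A_\gamma)=(T_\gamma\mu\otimes T_\gamma\mu')(A_\gamma).$$
The measure on the right is the same for all these paths, and the events are disjoint. Summation gives (4.4).

*Step 1: $\omega$ has finitely many infinite clusters.* Call a square $Q$ of the dual lattice, with edge set $E(Q)$, a trifurcation if two conditions hold:

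- $\omega\cap E(Q)$ is connected;
- it meets at least three infinite clusters of $\omega\setminus E(Q)$.

Suppose there are infinitely many infinite clusters with positive probability. Then some $Q$ of side at least two meets seven of them with positive probability. These contain seven distinct infinite clusters of $\omega\setminus E(Q)$, each containing a vertex of $Q$. At least three of the latter contain no corner of $Q$.

Change $\sigma$ at the sites inside $Q$ so that the overlap becomes a checkerboard there. This affects only $E(Q)$, and it puts all edges of $Q$ that are not on its rim into $\omega$. These edges connect all vertices of $Q$ other than the corners, and every rim edge has such a vertex as an endpoint. So $Q$ becomes a trifurcation. Finite spin changes preserve null sets of $\Gamma$. Therefore $Q$ is a trifurcation with positive probability.

Now take $cn^2$ vertex-disjoint translates of $Q$ in $\Lambda_n^*$. In each one that is a trifurcation, contract $\omega\cap E(Q)$ to a point. Removing such a point leaves at least three infinite pieces of its cluster. By the counting argument of [BK] there are at most $O(n)$ such points. By stationarity their expected number is of order $n^2$, a contradiction.

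*Step 2: there is no infinite cluster.* Otherwise, on the invariant event that one exists, choose one of the finitely many uniformly at random. This gives a nonempty stationary random set, which contains $o$ with positive probability. By Poincaré recurrence it then contains $ku$ for infinitely many $k\ge1$. But (4.4), (4.5) and the Borel–Cantelli lemma, conditionally on $(J,\Gamma,\Gamma')$, show that $o\leftrightarrow ku$ for only finitely many $k$.

*Step 3: the even parts agree.* Let $f$ depend on a finite edge set $\Delta$. Let $C$ be the union of the clusters of $\omega$ that contain an edge of $\Delta$. It is a cycle by Step 2. On the event $\{C=c\}$, flip both configurations along $c$. As above, this preserves the event and the measure on it. It also exchanges $\eta_\Delta$ and $\eta'_\Delta$. Summing over $c$ gives $\mu(f)=\mu'(f)$. ◇

**Proof of Theorem 2.1:** By (2.4), $D_\Gamma(pq)$ lies between the minimum and the maximum of $D_n^\xi(pq)$ over $\xi$. So Lemma 4.1 gives the upper bound in (2.5), and all of (2.5) if $\mathcal V=\{0\}$. Assume from now on that there is a nonzero slope. We show that all covariant states have the same even part.

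It suffices to treat states in which $\Gamma$ is a.s. extremal. Indeed, sample $\sigma$ from $\Gamma$ and condition on the tail field. This produces a covariant state with extremal values, whose average is $\Gamma$ ([Geo, Theorems 7.12 and 7.26], see also [CJK]). An extremal Gibbs measure is a limit of finite volume Gibbs measures with fixed boundary conditions. So $D_\Gamma\in\mathcal D(J)$.

Apply Proposition 3.2 to $D_\Gamma$ with $z=q$, and let $|x|\to\infty$. By (a), there is $G\in\mathcal G(J)$ such that (3.2) holds with $D=D_\Gamma$, $b(\cdot)=G(\cdot)$ and $z=q$, for all $p,q$ and all paths between them. These conditions are closed and covariant. By Lemma 3.3 we may take $(J,\Gamma,G)$ stationary. We treat each ergodic component separately. Let $v_0$ be its slope.

Take a path from $o$ to $q$ that stays within bounded distance of the straight segment. By (3.4), on this path $b\le\max(0,v_0\cdot q)+o(|q|)$. Therefore (3.2) gives
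$$D_\Gamma(oq)\ge v_0\cdot q-2\max(0,v_0\cdot q)-o(|q|)=-|v_0\cdot q|-o(|q|). \tag{4.6}$$

We improve this preliminary bound in two rounds. By rotation invariance there is a nonzero slope $v_1$ orthogonal to $v_0$. Choose $u\in\mathbb Z^2$ with $|v_1\cdot u|>|v_0\cdot u|$. Couple $\Gamma$ and $\Gamma^{v_1}$ conditionally independently given $J$. The resulting triple is stationary, and (4.2) and (4.6) imply (4.5). So the two even parts coincide. In particular,
$$D_\Gamma(oq)\ge-o(|q|).$$

Now let $v$ be any nonzero slope, and choose $u$ with $v\cdot u\neq0$. The same argument, with the improved bound in place of (4.6), shows that $\Gamma$ and $\Gamma^v$ have the same even part.

Two random variables that are a.s. equal and conditionally independent given $J$ are functions of $J$. So there is one function $\mu[J]$ which is a.s. the even part of every covariant state. Its defect free energy satisfies (4.2) for each nonzero slope. Taking finite nets in $\mathcal V$ as before, we obtain the lower bound in (2.5).

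For the last assertion, in either case, (2.4) and Markov's inequality give
$$\Gamma\big(D_n^\sigma(pq)\le D_\Gamma(pq)-\epsilon n\big)\le e^{-\epsilon n}.$$
There are $O(n^4)$ pairs $p,q$. The Borel–Cantelli lemma gives the lower bound for $D_n^\sigma$, and Lemma 4.1 gives the upper bound. ◇

**Proof of Theorem 2.3:** Covariant states exist by Lemma 3.3. Take one with $\Gamma$ extremal, and let $\bar\Gamma$ be its spin flip. We first show that $\Gamma\ne\bar\Gamma$.

Let $\sigma,\sigma'$ be independent samples of $\Gamma$. Since $\tau$ is a norm, Theorem 2.1 and Lemma 4.3 with $\Gamma'=\Gamma$ show that all clusters of $\omega$ are finite. Moreover, (4.4) and (2.5) give
$$\sum_{k,l\ge1}(\mu\otimes\mu)\big((-k,0)\leftrightarrow(l,0)\big)<\infty. \tag{4.7}$$

Say that a sign percolates if the overlap takes this sign along an infinite self-avoiding path of sites. We claim that exactly one sign percolates.

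Suppose neither does. For every $n$, the union of the constant-overlap clusters that meet $\Lambda_n$ is finite. Its outer boundary is a connected part of $\omega$ that surrounds $\Lambda_n$. This produces infinitely many connected pairs in (4.7), which has probability zero.

Next, each cluster of $\omega$ is the edge boundary of a finite set of sites. An infinite path of constant overlap never crosses $\omega$, so it lies outside all these sets. A path joining two such infinite paths therefore crosses each cluster an even number of times. So they carry the same sign, and the claim follows.

The percolating sign is a tail variable of $(\sigma,\sigma')$. The product of two extremal Gibbs measures is tail trivial [Geo, Theorem 7.19], so this sign is a.s. constant. It is reversed when $\sigma$ is flipped. Hence $\Gamma\ne\bar\Gamma$.

A flip-symmetric measure is determined by its even part. Thus $\frac12(\Gamma+\bar\Gamma)$ is a function of $J$, and so is the unordered pair of its extremal components. If $(J,\Gamma')$ is any covariant state, then $\Gamma'$ has even part $\mu[J]$. Therefore
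$$\tfrac12(\Gamma'+\bar\Gamma')=\tfrac12(\Gamma+\bar\Gamma).$$
By uniqueness of the extremal decomposition, $\Gamma'$ is a convex combination of $\Gamma$ and $\bar\Gamma$. ◇

**Remark:** Independence was used only for (3.3), ergodicity and rotation invariance. The three theorems therefore hold as well for bounded stationary ergodic couplings whose law is invariant under rotation by $\pi/2$.

## V. Examples

We check that $\tau$ is the familiar quantity for ferromagnets, and that both alternatives occur in the presence of frustration.

**(i) Random ferromagnets:** Let $J_e\ge0$ and $\beta<\infty$. Let $\langle\cdot\rangle$ be the dual Ising model on $\Lambda^*$, with spins $s$ and couplings $K_e$ given by $\tanh K_e=e^{-2\beta J_e}$. Let $T$ be the set of rim plaquettes at which $\xi$ changes sign. The contour expansion and Griffiths' inequality give
$$e^{-\beta D^\xi_\Lambda(S)}=\frac{\langle s_Ts_S\rangle}{\langle s_T\rangle}\ge\langle s_S\rangle=e^{-\beta D^+_\Lambda(S)}.$$
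So the maximum in (2.7) is attained at $\xi=+$, and $\tau$ is the usual quenched surface tension.

**(ii) The Edwards–Anderson spin glass:** Let the law of $J_e$ be symmetric and $\beta<\infty$. Then $\mathbb ED_n^+(pq)=0$. View the finite volume plus measure from a uniformly chosen site and pass to a weak limit. By (i) and uniform integrability, this gives a covariant state with $\mathbb ED_\Gamma(pq)=0$. Theorem 2.1 then yields $\tau\equiv0$. By Lemma 4.1,
$$\max_{\xi}\ \max_{p,q\in\Lambda_n^*}|D_n^\xi(pq)|=o(n)\quad\text{a.s.}$$
So no boundary condition, however well adapted to the couplings, creates a wall with positive tension. This covers the $\pm J$ distribution. It does not exclude spin glass order, which would involve a sublinear stiffness.

**(iii) Biased couplings:** Suppose that $\kappa=\mathbb Ee^{-2tJ_e}<1/3$ for some finite $t$ with $0<t\le\beta$. We use the Peierls estimate of [HM], [DKLP].

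Take the plus boundary condition. Every edge set with boundary $pq$ is the disjoint union of a cycle and a self-avoiding path $P$ from $p$ to $q$. Since $t\le\beta$, this gives
$$e^{-tD^+_\Lambda(pq)}\le\sum_P\exp\Big(-2t\sum_{e\in P}J_e\Big).$$
The expectation of the right side is at most $C(3\kappa)^{|q-p|_1}$. Theorem 2.2 then implies
$$\tau(x)\ge\frac{|x|_1}{t}\log\frac1{3\kappa}>0.$$

Two standard cases satisfy the assumption:

- the $\pm J$ model with $\mathbb P(J_e=-1)=\epsilon\in(0,0.028]$, for $\beta\ge\frac14\log\frac{1-\epsilon}{\epsilon}$;
- Gaussian couplings with variance one and mean $m>\sqrt{2\log3}$, for $\beta\ge m/2$.

These conditions serve only to show that $\tau$ can be positive. Theorems 2.1 and 2.2 hold throughout the phase diagram, and Theorem 2.3 holds on the entire region of positive tension.
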